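# The speed of pushed fronts in rank-based branching diffusions: sharp finite-population corrections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ Brownian particles on the line which branch and are removed at rates depending on their rank. Their tail distribution function approximates a monostable reaction–diffusion equation, whose minimal front is assumed to be pushed. We determine, with its constant, the leading correction to the speed of this front. Depending on an exponent $\alpha>1$ attached to the front, the correction has order $N^{1-\alpha}$, $N^{-1}\log N$ or $N^{-1}$, with the transition at $\alpha=2$. For these systems, this proves the transition between semi-pushed and fully pushed speeds predicted by Birzu, Hallatschek and Korolev. The proof applies Itô's formula to an approximate solution of the backward Kolmogorov equation on the space of measures.

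## 1 Introduction

A monostable reaction–diffusion equation
$$\partial_tU=\partial_x^2U+f(U)\tag{1.1}$$
describes a population invading an empty habitat. Steep initial data travel at the minimal wave speed $c\ge2\sqrt{f'(0)}$. The front is called *pulled* when equality holds and *pushed* otherwise. Since (1.1) is a limit of finite populations, one asks how the speed $V_N$ of a population of size $N$ differs from $c$. For pulled fronts, Brunet and Derrida [5] predicted a correction of order $(\log N)^{-2}$. This was proved by Bérard and Gouéré [2] for particles selected by rank, and by Mueller, Mytnik and Quastel [19] for the stochastic KPP equation.

Pushed fronts behave differently. Let $\alpha>1$ be the ratio of the two roots of $z^2-cz+f'(0)$. Cutting off $f$ below $1/N$ changes the speed by an amount of order $N^{-(1-1/\alpha)}$ [14], whereas perturbation theory in the noise suggests effects of order $N^{-1}$, cf. [17]. Birzu, Hallatschek and Korolev [4] predicted that the true order is $N^{-1}$ for $\alpha>2$ (*fully pushed* fronts) and $N^{1-\alpha}$ for $\alpha<2$ (*semi-pushed* fronts). The closest rigorous work is that of Tourniaire [21], continued in [9]. It finds the time scale $N^{\alpha-1}$ in a branching Brownian motion with space-dependent branching and absorption. In that model the particles do not interact and the speed is a prescribed parameter. For bistable nonlinearities, see the genealogical results of Etheridge and Penington [8]. To our knowledge, the prediction for the speed has not been proved for any interacting system with a pushed limit (1.1).

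We prove it for rank-based branching diffusions, a class of the kind studied in [10, 11, 18] which realizes every $f$. We show that
$$V_N=c+(\kappa+o(1))\,r_N,\qquad r_N:=\begin{cases}N^{1-\alpha},&1<\alpha<2,\\ N^{-1}\log N,&\alpha=2,\\ N^{-1},&\alpha>2,\end{cases}\tag{1.2}$$
with an explicit constant $\kappa$, which is negative for $\alpha\le2$.

Our starting point is the argument of Cao, Ren and Tan [6] for McKean–Vlasov branching diffusions; see [7] for the case without branching. They evaluate a solution of the backward Kolmogorov equation along the empirical measure. The first-order terms cancel, and the weak error is $N^{-1}$ times an integral of second derivatives. Here the horizon is infinite, and the value function is the exponential of the eventual position of the front. For $\alpha>2$, the second-order term gives $\kappa/N$. For $\alpha\le2$, it diverges at the leading edge, and we resum it using McKean's product representation [16]. We also use Sattinger's weighted spaces [20], a phase equation as in Krüger and Stannat [15], and exponentially weighted particle counts as in [3, 21].

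Section 2 presents the model and the theorem, and Section 3 contains the proof. Three auxiliary lemmas are proved in Appendices A, B and C.

## 2 Main results

We collect facts about the deterministic front in Section 2.1, define the particle system in Section 2.2, and state the theorem in Section 2.3.

### 2.1 Preliminaries

We write $\langle g,m\rangle$ for the integral of $g$ against a measure or a function $m$ on $\mathbb R$.

**Assumption 2.1.** The function $f\in C^3([0,1])$ vanishes at $0$ and $1$ and is positive in between. Moreover $r:=f'(0)>0$, $f'(1)<0$, and the minimal wave speed satisfies $c>2\sqrt r$.

Let $\lambda<\alpha\lambda$ be the roots of $z^2-cz+r$, and put $s:=(\alpha-1)\lambda=c-2\lambda$. Let $\phi$ be the decreasing solution of
$$\phi''+c\phi'+f(\phi)=0,\qquad \phi(-\infty)=1,\quad\phi(0)=\tfrac12,\quad\phi(+\infty)=0,$$
and let $p:=-\phi'$. It is classical [1, 12] that a pushed front decays at the faster rate. Precisely, $p(x)=p_\infty e^{-\alpha\lambda x}+O(e^{-2\alpha\lambda x})$ as $x\to+\infty$, where $p_\infty>0$, and this expansion may be differentiated. As $x\to-\infty$, the functions $1-\phi$, $p$, $p'$ are $O(e^{\lambda_*x})$ for some $\lambda_*>0$.

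Set
$$\mathcal L:=\partial_x^2+c\partial_x+f'(\phi),\qquad \psi:=\frac{e^{cx}p}{\langle e^{cx},p^2\rangle},\qquad\psi_\infty:=\frac{p_\infty}{\langle e^{cx},p^2\rangle}.$$
Then $\mathcal Lp=0$, $\mathcal L^*\psi=0$, $\langle\psi,p\rangle=1$, and
$$|\psi-\psi_\infty e^{\lambda x}|+|\lambda\psi-\psi'|\le C\min(e^{\lambda x},e^{-sx}).\tag{2.1}$$

Fix $a\in(\lambda,\alpha\lambda)$ with $a\le3\lambda/2$. Fix $\rho\in(0,\lambda_*/2)$ and $\gamma\in(0,s)$ such that $(2\rho+\gamma)^2+c(2\rho+\gamma)<|f'(1)|/4$. If $\alpha>2$, we also require $2a<\alpha\lambda$ and $\gamma^2+4\lambda\gamma<\lambda^2(\alpha-2)/2$. Let $H$ be the Hilbert space with norm
$$\|g\|:=\|wg\|_{L^2},\qquad w(x):=e^{ax}+e^{-\rho x}.$$
Finally, fix $k\in C_c^\infty(\mathbb R)$ with $\langle k,p\rangle=1$.

**Lemma 2.2.** *The operator $g\mapsto\mathcal Lg-\langle k,g\rangle p$ generates a semigroup $(S_t)$ on $H$. For some $\omega>0$,*
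$$\|S_tg\|\le Ce^{-\omega t}\|g\|,\qquad\|S_tg'\|\le Ct^{-1/2}e^{-\omega t}\|g\|,\qquad\|S_t\delta_y\|\le Ct^{-1/4}e^{-\omega t}w(y).$$

The proof is given in Appendix A.

### 2.2 The rank-based branching diffusion

**Assumption 2.3.** The functions $B,D\in C^3([0,1])$ are nondecreasing, vanish at $0$, and satisfy $B-D=f$ and $D'(0)>0$.

Write $\beta:=B(1)=D(1)$, $b_0:=B'(0)$ and $d_0:=D'(0)$. Every $f$ is covered, for instance by $B(u)=\beta u$ with $\beta>\max f'$. For $1\le i\le N$, set
$$b_i:=N\big(B(\tfrac iN)-B(\tfrac{i-1}N)\big),\qquad d_i:=N\big(D(\tfrac iN)-D(\tfrac{i-1}N)\big),\qquad f_i:=b_i-d_i.$$
The $N$ particles move as independent Brownian motions with generator $\partial_x^2$. Their ranked positions are $X^1_t\ge\dots\ge X^N_t$. For each pair $(i,j)$, at rate $b_id_j/(\beta N)$, the particle of rank $j$ is replaced by a copy of the particle of rank $i$.

We work in the frame moving at speed $c$, and put
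$$x_i:=X^i_t-ct,\qquad\mu_t:=\frac1N\sum_i\delta_{x_i},\qquad U_t(x):=\mu_t((x,\infty)).$$
Summation by parts shows that, if $F(0)=0$ and $G(-\infty)=0$,
$$\sum_i\big(F(\tfrac iN)-F(\tfrac{i-1}N)\big)G(x_i)=\langle G',F(U_t)\rangle.\tag{2.2}$$
For a tail function $U$ with $\mu=-dU$, define a measure $\nu_U$ on elementary perturbations $\mathsf e$ by
$$\int Q(\mathsf e)\,\nu_U(d\mathsf e):=2\int Q(\delta_x)\,\mu(dx)+\frac1\beta\iint Q\big(\mathbf 1_{(-\infty,x)}-\mathbf 1_{(-\infty,y)}\big)\,dB(U(x))\,dD(U(y)).$$

**Proposition 2.4 (Itô's formula).** *For $G\in C^2(\mathbb R)$,*
$$d\langle G,\mu_t\rangle=\frac1N\sum_i(G''-cG'+f_iG)(x_i)\,dt+dM_t(G'),$$
*where $M(g)$ is a local martingale, linear in $g$, with predictable bracket $N^{-1}\int\langle g,\mathsf e\rangle^2\nu_{U_t}(d\mathsf e)\,dt$. In the sense of distributions,*
$$dU=\big(U''+cU'+f(U)\big)dt+dM.\tag{2.3}$$

*Proof.* The Brownian motions contribute the bracket $2N^{-1}\langle g^2,\mu_t\rangle dt$. The event $(i,j)$ changes $\langle G,\mu_t\rangle$ by $(G(x_i)-G(x_j))/N$. Its rates sum to $b_i$ over $j$, and to $d_j$ over $i$. Equation (2.3) then follows from (2.2). ∎

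### 2.3 The correction to the speed

Let $q$ be the Fisher–KPP wave of speed $c$, that is, the increasing solution of
$$q''-cq'+rq-b_0q^2=0,\qquad q(+\infty)=r/b_0<1,$$
normalized by $q(x)\sim e^{\lambda x}$ as $x\to-\infty$. It exists because $c>2\sqrt r$, and $q'\le Cq$ [1]. For $\alpha\le2$, define
$$\kappa:=-\frac{\Gamma(\alpha)}\lambda\,b_0\,p_\infty\,\psi_\infty^\alpha\,A,\qquad A:=\begin{cases}\int_{\mathbb R}e^{-\alpha\lambda z}q(z)^2\,dz,&\alpha<2,\\1/\lambda,&\alpha=2.\end{cases}\tag{2.4}$$
For $\alpha>2$, define
$$\mathcal B(g):=\tfrac12\langle\psi f''(\phi),g^2\rangle+\langle k,g\rangle\langle\lambda\psi-\psi',g\rangle,\qquad\mathcal Q(\mathsf e):=\int_0^\infty\mathcal B(S_t\mathsf e)\,dt,$$
$$\kappa:=\int\Big(\mathcal Q(\mathsf e)-\frac\lambda2\langle\psi,\mathsf e\rangle^2\Big)\nu_\phi(d\mathsf e).\tag{2.5}$$
This integral converges by Lemma 2.2, since $\langle w^2,p\rangle<\infty$.

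**Theorem 2.5.** *Let Assumptions 2.1 and 2.3 hold, and let $r_N$ be as in (1.2). There is a deterministic sequence $\vartheta_N\to0$ such that, for all large $N$ and every initial configuration, almost surely,*
$$c+(\kappa-\vartheta_N)r_N\le\liminf_{t\to\infty}\frac{X^N_t}t\le\limsup_{t\to\infty}\frac{X^1_t}t\le c+(\kappa+\vartheta_N)r_N.$$

**Remark 2.6.** (i) The value $\alpha=2$ corresponds to $c/(2\sqrt r)=3/(2\sqrt2)$, the threshold found in [4]. For $f(u)=u(1-u)(1+mu)$ with $m>2$, one has $\alpha=m/2$. The front is then slowed down by order $N^{1-m/2}$ for $2<m<4$.

(ii) We do not determine the sign of $\kappa$ for $\alpha>2$, nor exclude that it vanishes for particular $B,D$. The proof uses that $U_t$ is monotone in $x$, so it does not cover the equation with Wright–Fisher noise.

## 3 Proofs

Section 3.1 introduces the value function and states an estimate over one long block of time. Section 3.2 bounds the fluctuations within a block. The block estimate is proved in Sections 3.3 and 3.4, and the blocks are joined in Section 3.5.

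### 3.1 An approximate value function

Put
$$L:=\log N,\qquad\Lambda:=\log L,\qquad K:=\Lambda^2,\qquad\varepsilon:=1/K,\qquad T:=\varepsilon/r_N.$$
Let $\eta\in(0,\eta_0]$, where $\eta_0$ is a small constant, and take $N$ large depending on $\eta$. Constants $C$, also those implicit in $\lesssim$, do not depend on $N$ or $\eta$. We write $o_\eta(1)$ for terms that vanish as $\eta\to0$, uniformly in $N$.

The letter $\iota$ stands for any *negligible* term, meaning $O(L^{-\gamma'})$ for some $\gamma'>0$ when $\eta$ is fixed. Note that $K^C\iota$ is again negligible, and that $\iota=o(\varepsilon/K^2)$.

For a fixed function $g$, write $g_\xi:=g(\cdot-\xi)$. Let $W(x):=e^{\lambda x}+e^{-\rho x}$. A configuration $U$ is *clean around $\xi$* if
$$\langle W_\xi,|U-\phi_\xi|\rangle\le1/L.$$
Until Section 3.5, $U_0$ is clean around $0$, and all estimates are uniform in such $U_0$.

Define the phase $\xi_t$, the deviation $v_t$ and the value $Y_t$ by
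$$v_t:=U_t-\phi_{\xi_t},\qquad\dot\xi_t=\langle k_{\xi_t},v_t\rangle,\quad\xi_0=0,\qquad Y_t:=e^{\lambda\xi_t}\big(1+\lambda\langle\psi_{\xi_t},v_t\rangle\big).$$
A time $t$ is *clean* if $U_t$ is clean around $\xi_t$. At such a time, $Y_t=e^{\lambda\xi_t}(1+O(1/L))$.

Let $\mathcal R:=f(U)-f(\phi_\xi)-f'(\phi_\xi)v=O(v^2)$. By (2.3),
$$dv=\big(v''+cv'+f'(\phi_\xi)v-\dot\xi p_\xi+\mathcal R\big)dt+dM.\tag{3.1}$$
Using $\mathcal L^*\psi=0$ and $\langle\psi,p\rangle=1$, we get
$$dY=\lambda e^{\lambda\xi}\Big(\langle\psi_\xi,\mathcal R\rangle+\dot\xi\,\langle(\lambda\psi-\psi')_\xi,v\rangle\Big)dt+\lambda e^{\lambda\xi}\,dM(\psi_\xi).\tag{3.2}$$
Thus $Y$ solves the backward equation up to a quadratic error. By (2.1), this error can be small even when particles far ahead make $\langle\psi_\xi,v\rangle$ of order one.

Consider the following *failure* conditions:

- (F1) $\langle W,\mu_t\rangle\ge K$;
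- (F2) $\|v_t\|_\infty\ge\eta$;
- (F3) $\xi_t\le-2\eta$;
- (F4) $t=2T$;
- (F5) $\alpha>2$ and $Y_t\ge e^{3\lambda\eta}$.

The block ends at the first time $\tau$ at which either a failure condition holds, or the time is clean and satisfies $t\ge T$ or $|\xi_t|\ge\eta$. The block *fails* if a failure condition holds at $\tau$.

A jump at most doubles $\langle W,\mu\rangle$, and changes $\|v\|_\infty$ by at most $1/N$. Also $U(x)\le e^{-\lambda x}\langle W,\mu\rangle$. Hence, for $t\le\tau$,
$$\langle W,\mu_t\rangle\le2K,\quad\|v_t\|_\infty\le2\eta,\quad e^{-2\lambda\eta}\le e^{\lambda\xi_t}\le8K,\quad|v_t(x)|\le CKe^{-\lambda x},\quad\max_i|x_i|\le CL.\tag{3.3}$$
Since $v\ge-\min(2\eta,\phi_\xi)$,
$$Y\ge(1-o_\eta(1))e^{\lambda\xi}+\lambda e^{\lambda\xi}\langle\psi_\xi,v^+\rangle.\tag{3.4}$$
For small $\eta_0$ it follows that $\frac12\le Y\le CK$ and $\langle e^{\lambda x},\mu\rangle\le CY$ on $[0,\tau]$. If $\alpha>2$, then $|\xi_t|+|Y_t-1|=o_\eta(1)$ for $t<\tau$.

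Translation by $\xi_t$ changes each of our weighted norms by a factor at most $K^C$. When $\alpha>2$ the factor is at most $C$. We write $\tilde g:=g(\cdot+\xi_t)$.

**Proposition 3.1.** *The block fails with probability $O(\varepsilon/K)$. Moreover,*
$$\mathbb E\tau=(1+o(1))T,\qquad\lambda^{-1}\,\mathbb E\log Y_\tau=\big(\kappa+o(1)+o_\eta(1)\big)\varepsilon.$$

### 3.2 Fluctuations within a block

Let $\sigma$ be the convolution of $\min(e^{\gamma x},1)$ with a smooth probability density supported in $[-1,1]$. Then
$$\sigma=1\text{ on }[1,\infty),\qquad\sigma\le Ce^{\gamma x},\qquad0\le\sigma'\le\gamma\sigma,\qquad\sigma''\le\gamma\sigma'.$$

**Lemma 3.2.** *One has $\langle W^2,v_0^2\rangle\le C/L$ and $\mathbb P(\langle e^{-\rho x},\mu_\tau\rangle\ge K/2)\le C\varepsilon/K^2$. For $\ell\ge0$ and $m(x)=e^{-2\rho x}\sigma(-x-\ell)$,*
$$\frac1N\,\mathbb E\int_0^\tau\langle m,\mu_t\rangle\,dt\le C\Big(\frac1L+e^{-\gamma\ell}\frac TN\Big).$$
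*If $\alpha>2$, the same bound holds for $m(x)=e^{2\lambda x}\sigma(x-\ell)$.*

The proof is given in Appendix B. For $\ell\ge0$, set
$$\|g\|_\ell^2:=\int W(x)^2e^{-\lambda(x-\ell)^+}g(x)^2\,dx.$$
Then $\|g\|_\ell\le C\|g\|$, and the drift in (3.2) is bounded by $K^C\|v\|_0^2$.

We split the noise into a far part and a near part. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Let $R:=1$ if $\alpha\le2$, and $R:=\Lambda$ if $\alpha>2$. Denote by $(P_t)$ the semigroup of $\partial_x^2+c\partial_x+r$, and define
$$\zeta_t:=P_t(\chi_1v_0)+\int_0^{t\wedge\tau}P_{t-t'}(\chi_R\,dM_{t'}),\qquad n_t:=\int_0^{t\wedge\tau}S_{t-t'}\big[((1-\chi_R)\,dM_{t'})(\cdot+\xi_{t'})\big].$$
A *window* is a time interval of length at most $L^6$.

**Proposition 3.3.** *The following bounds hold for all $\ell\ge0$.*

*(i) If $\alpha\le2$, then $\mathbb E\int_0^\tau\|v\|_\ell^2\,dt\le(1+\ell)\iota$.*

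*(ii) If $\alpha>2$, then*
$$\mathbb E\int_0^\tau\|v\|_\ell^2\,dt\le C\varepsilon+(1+\ell)\iota,\qquad\mathbb E\int_0^\tau\|\tilde v-n\|_0^2\,dt\le C\eta^2\varepsilon+\iota,\qquad\mathbb E\int_\tau^\infty\|n\|^2\,dt\le\iota.$$

*(iii) In both cases, $\mathbb E\sup_I\int_I\|v\|_\ell^2\,dt\le(1+\ell)\iota$, where $I$ ranges over the windows in $[0,\tau]$.*

*Proof. Step 1: the two convolutions.* We have
$$P_t\delta_y(x)=e^{\lambda(y-x)}(4\pi t)^{-1/2}e^{-(x-y+st)^2/(4t)}.$$
With $\mathsf K_0(z)\le Cz^{-1/2}e^{-z}$ the modified Bessel function,
$$\int_0^\infty P_t\delta_y(x)^2\,dt=\frac{e^{(2\lambda+s)(y-x)}}{2\pi}\mathsf K_0(s|x-y|)\lesssim\frac{e^{2\lambda(y-x)}e^{-2s(x-y)^+}}{|x-y|^{1/2}}.\tag{3.5}$$
Hence, for $y\ge1$,
$$\int_0^\infty\|\mathbf 1_{x\ge0}P_t\delta_y\|_\ell^2\,dt\lesssim(1+\ell)\,e^{2\lambda y}y^{-1/2}.$$
The factor $y^{-1/2}$ is essential. It expresses that a perturbation born far ahead spreads out before it meets the front.

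We apply Itô's isometry and Fubini's theorem. The jumps and the initial datum are superpositions of Dirac masses, and are handled by Minkowski's inequality. This gives
$$\mathbb E\int_0^\infty\|\mathbf 1_{x\ge0}\zeta\|_\ell^2\,dt\lesssim(1+\ell)(L^{-2}+\mathcal I),\qquad\mathcal I:=\frac1N\mathbb E\int_0^\tau\langle e^{2\lambda x}x^{-1/2}\mathbf 1_{x\ge R},\mu_t\rangle\,dt.\tag{3.6}$$
In the same way, with $\bar w(x):=w(x\wedge(R+1))$, Lemma 2.2 gives
$$\mathbb E\int_0^\infty\|n\|^2\,dt\le\frac{K^C}N\,\mathbb E\int_0^\tau\langle\bar w^2,\mu_t\rangle\,dt,\tag{3.7}$$
where $K^C$ may be replaced by $C$ if $\alpha>2$.

*Step 2: the remainder.* Let $u:=v-\chi\zeta$. By (3.3), (3.5) and $a<\alpha\lambda$, we have $u\in L^2(0,\tau;H)$ almost surely. By Lemma 3.2, $\|u_0\|^2\le C/L$. Equation (3.1) yields
$$du=\big(u''+cu'+f'(\phi_\xi)u-\langle k_\xi,u\rangle p_\xi+F+2(\chi'\zeta)'\big)dt+(1-\chi_R)\,dM,$$
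where
$$F:=\mathcal R+(f'(\phi_\xi)-r)\chi\zeta-\langle k_\xi,\chi\zeta\rangle p_\xi-(\chi''-c\chi')\zeta.$$
We have $|\mathcal R|\lesssim\eta|u|+|v||\chi\zeta|$ and $|v|+|f'(\phi_\xi)-r|\lesssim Ke^{-\lambda x}$. Since $2(a-\lambda)\le\lambda$,
$$\|\tilde F\|+\|\widetilde{\chi'\zeta}\|\le C\eta\|\tilde u\|+K^C\|\mathbf 1_{x\ge0}\zeta\|_0.$$
Translate the equation by $\xi$ and test it against the adjoint semigroup. For $t\le\tau$, this gives
$$\tilde u_t=S_tu_0+n_t+\int_0^tS_{t-t'}\Big(\tilde F+\partial_x\big(\dot\xi\tilde u+2\widetilde{\chi'\zeta}\big)\Big)_{t'}\,dt'.$$
Here $|\dot\xi|\le C\eta$, and the kernels in Lemma 2.2 are integrable in time. Let $[\![\cdot]\!]$ denote either the norm of $L^2(0,\tau;H)$, or the supremum of the $L^2(I;H)$ norms over windows $I\subset[0,\tau]$. Convolution with an integrable kernel is bounded for both. For small $\eta_0$, we can therefore absorb the term $C\eta[\![\tilde u-n]\!]$, and obtain
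$$[\![\tilde u-n]\!]^2\le C\eta^2[\![n]\!]^2+\frac CL+K^C\int_0^\infty\|\mathbf 1_{x\ge0}\zeta\|_0^2\,dt.\tag{3.8}$$

Put $\mathcal V:=\mathbb E\int_0^\tau\|v\|_0^2\,dt$, which is finite by (3.3).

*Step 3: the case $\alpha\le2$.* Now $T/N\le1/L$, so (3.7) is negligible by Lemma 3.2. By (3.6) and (3.8),
$$\mathbb E\int_0^\tau\|v\|_\ell^2\,dt\le(1+\ell)(\iota+K^C\mathcal I).\tag{3.9}$$

We split $\mathcal I$ at $x=\sqrt L$. Since $Y\le CK$, Itô's formula for $Y^2$ shows that the expected bracket of the martingale in (3.2) is at most $K^C(1+\mathcal V)$. For $x\ge\sqrt L$ we have $e^{\lambda x}\le Ce^{\lambda\xi}\psi_\xi(x)$. The continuous part of this bracket therefore bounds the contribution of $x\ge\sqrt L$ by $L^{-1/4}K^C(1+\mathcal V)$.

For the remaining part,
$$\langle e^{2\lambda x}\mathbf 1_{[1,\sqrt L]},\mu\rangle\lesssim\int_0^{\sqrt L}e^{2\lambda x}U\,dx\le K^C\sqrt L\,e^{(2-\alpha)\lambda\sqrt L}+e^{C\sqrt L}\|v\|_0.$$
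The first term, multiplied by $T/N$, is negligible both for $\alpha<2$ and for $\alpha=2$. The second contributes at most $N^{-1}e^{C\sqrt L}(2T\mathcal V)^{1/2}$.

Thus $\mathcal I\le\iota(1+\mathcal V)$. Inserting this in (3.9) with $\ell=0$ shows that $\mathcal V$ and $\mathcal I$ are negligible. This proves (i), and hence (iii) for $\alpha\le2$.

*Step 4: the case $\alpha>2$.* Since $R=\Lambda$, Lemma 3.2 shows that $\mathcal I$ is negligible. As $2a<\alpha\lambda$,
$$\langle\bar w^2,\mu\rangle\lesssim1+\langle e^{-2\rho x},\mu\rangle+\int_0^{R+1}e^{2ax}U\,dx\lesssim1+\langle e^{-2\rho x},\mu\rangle+L^C\|v\|_0.\tag{3.10}$$
So (3.7) is at most $C\varepsilon+\iota(1+\mathcal V)$. Together with (3.6) and (3.8), this gives first $\mathcal V\le C\varepsilon$, and then the first two bounds in (ii).

Next write $n=n^-+n^\circ$ by multiplying the noise by $1-\chi_{-R}$ and $\chi_{-R}$. The isometry and Lemma 3.2 give $\mathbb E\int_0^\infty\|n^-\|^2dt\le\iota$. The noise in $n^\circ$ is supported in $|x|\le R+1$. The Burkholder–Davis–Gundy inequality in $H$ therefore gives $\mathbb E\|n^\circ_t\|^4\le L^CN^{-2}$. For windows $I\subset[0,3T]$,
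$$\mathbb E\sup_I\Big(\int_I\|n^\circ\|^2\,dt\Big)^2\le L^6\int_0^{3T}\mathbb E\|n^\circ_t\|^4\,dt\le\frac{L^C}N.$$
Hence $\mathbb E\sup_I\int_I\|n\|^2dt\le\iota$, and (iii) follows from (3.8). For $t\ge\tau$ we have $n_{t+j}=S_jn_t$, so $\int_\tau^\infty\|n\|^2dt\lesssim\int_\tau^{\tau+1}\|n\|^2dt$. This proves the last bound in (ii). ∎

We now show that failures are rare. Write $\mathcal E(z):=e^{-z}-1+z$ and $J:=Y_\tau-1$.

**Lemma 3.4.** *Outside an event of probability $O(\varepsilon/K^2)$, the following hold. The unclean times in $[0,\tau]$ have measure less than $L^6$, one has $\tau\le T+L^6$, and none of (F2)–(F5) holds at $\tau$. The probability of (F5) is negligible.*

*If moreover $\mathbb E\,\mathcal E(J)=O(\varepsilon)$, then the block fails with probability $O(\varepsilon/K)$, and $\tau/T\to1$ in probability.*

*Proof.* Fix $\ell:=7\Lambda/\gamma$. Each of the next three statements holds outside an event of negligible probability.

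(a) The unclean times in $[0,\tau]$ have measure less than $L^6$. Indeed, all particles lie in $[-CL,CL]$, so $\langle W,|v|\rangle\lesssim\sqrt L\,\|v\|_{CL}+N^{-\gamma'}$ for some $\gamma'>0$. At an unclean time, $\|v\|_{CL}^2\ge K^{-C}L^{-3}$. By Proposition 3.3, the expected measure of such times is at most $K^CL^4$.

(b) On every window $I\subset[0,\tau]$, one has $\int_I\|v\|_\ell^2dt\le\iota$. This follows from Proposition 3.3(iii).

(c) Given a predictable $g_t$ with $\|g_t\|_\infty+\|g_t\|_{L^1}\le L^C$, the increments of $\int dM_t(g_t)$ over windows in $[0,\tau]$ are at most $N^{-1/8}$. Indeed, the oscillation on one window has fourth moment at most $L^CN^{-2}$, and $N$ windows cover $[0,2T]$.

We work on these events, using (c) for finitely many $g$. By (a), there is a clean time $t_0<\tau$ with $\tau-t_0\le L^6$. Since the block did not end there, $t_0<T$ and $|\xi_{t_0}|<\eta$. This gives $\tau\le T+L^6$ and excludes (F4).

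*Condition (F2).* The function $U$ is monotone and $\phi$ is continuous. Hence there exist $\eta'>0$ and finitely many $g\in C_c^\infty$ such that $\|v\|_\infty\ge\eta$ forces $|\langle g_\xi,v\rangle|\ge\eta'$ for one of them. The process $\langle g_\xi,v\rangle$ starts at $O(1/L)$ and has bounded drift. By (c), its modulus would exceed $\eta'/2$ on an interval of fixed length before $\tau$. This contradicts (b).

*Condition (F3).* We show that the front cannot retreat within a window. Let
$$g(x):=\lambda\psi_\infty e^{\lambda x}\sigma(x-\ell),\qquad Y^\flat:=Y-\langle g,U\rangle.$$
Since $\sigma''\le s\sigma'$, we have $g''-cg'+rg\le0$. As $U\ge0$, the drift of $\langle g,U\rangle$ is at most
$$C\langle g,U^2\rangle\le K^Ce^{-\gamma\ell}+C\|v\|_0^2,\qquad e^{-\gamma\ell}=L^{-7}.$$
The martingale part of $Y^\flat$ has integrand $\lambda e^{\lambda\xi}\psi_\xi-g$, to which (c) applies by (2.1). With (b), it follows that $Y^\flat$ decreases by at most $\iota$ on any subinterval of $[t_0,\tau]$. Furthermore,
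$$|Y^\flat-e^{\lambda\xi}|=\big|\langle\lambda e^{\lambda\xi}\psi_\xi-g,v\rangle-\langle g,\phi_\xi\rangle\big|\le K^C\|v\|_\ell+\iota.$$
By (b), this is negligible outside a subset of $[t_0,\tau]$ of negligible measure. Since $\xi$ is Lipschitz, $\xi_\tau\ge\xi_{t_0}-\iota>-2\eta$.

*Condition (F5).* Let $\alpha>2$. The drift of $Y$ over $[t_0,\tau]$ is negligible by (b). Its martingale part coming from $(1-\chi_R)\psi_\xi$ is negligible by (c). The part coming from $\chi_R\psi_\xi$ has negligible expected bracket on $[0,\tau]$, by Lemma 3.2. By Doob's inequality, $Y_\tau\le Y_{t_0}+\iota<e^{3\lambda\eta}$ outside an event of negligible probability.

*Condition (F1).* By Lemma 3.2, outside an event of probability $O(\varepsilon/K^2)$, (F1) implies $\langle e^{\lambda x},\mu_\tau\rangle\ge K/2$. Then $Y_\tau\ge K/C$, which has probability $O(\mathbb E\,\mathcal E(J)/K)$.

Finally, if the block ends before $T$ without failing, then $|J|\ge\eta/C$. This has probability $O(\mathbb E\,\mathcal E(J)/\eta^2)$, which tends to $0$. ∎

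### 3.3 Proof of Proposition 3.1 for $\alpha\le2$

In this regime, the second-order terms generated by $Y$ are dominated by single particles far ahead. We cancel them with a corrector built from $q$. Define
$$l:=-\log(1-q),\qquad h:=e^{\lambda x}-l,\qquad\mathcal S:=(l')^2+b_0\mathcal E(l)+d_0\mathcal E(-l).$$

**Lemma 3.5.** *One has $h''-ch'+rh=-\mathcal S$, and*
$$0\le l,\,l'\le C\min(1,e^{\lambda x}),\qquad 0\le h\le e^{\lambda x},\qquad0\le h'\le\min(\alpha\lambda h,\lambda e^{\lambda x}).$$
*As $x\to-\infty$, $h(x)\sim s^{-1}b_0Ae^{\alpha\lambda x}$ if $\alpha<2$, and $h(x)\sim s^{-1}b_0|x|e^{2\lambda x}$ if $\alpha=2$.*

The proof is given in Appendix C. Fix $\theta>0$, on which constants may now depend. Define $x_N$ by $e^{-\lambda x_N}=\theta\psi_\infty/N$, and set
$$y(x):=e^{\lambda(x-x_N)},\qquad h_*:=h(\cdot-x_N),\qquad l_*:=l(\cdot-x_N).$$
By Lemma 3.5,
$$Nh_*(x)\lesssim r_N(1+|x|)e^{\alpha\lambda x},\qquad\frac{Nh_*(x)}{r_N}\longrightarrow\frac{b_0A}s(\theta\psi_\infty)^\alpha e^{\alpha\lambda x},\tag{3.11}$$
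the convergence being locally uniform. The corrected value function is
$$\Phi_t:=\exp\Big(-\theta Y_t+\sum_ih_*(x_i)\Big).$$

*Step 1: the size of $\Phi$.* We have
$$0\le\sum_ih_*(x_i)\le N\langle h_*',\phi_\xi\rangle+N\langle h_*',v^+\rangle.$$
Use (3.11) for $x\le\sqrt L$. For $x\ge\sqrt L$, use $Nh_*'\le\theta\lambda\psi_\infty e^{\lambda x}$ and (2.1). This gives
$$N\langle h_*',\phi_\xi\rangle\le\iota,\qquad Nh_*'\le\theta\lambda e^{\lambda\xi}\psi_\xi+\iota e^{\lambda x}.$$
By (3.4), for $t\le\tau$,
$$e^{-\theta Y_t}\le\Phi_t\le2\exp\big(-\tfrac\theta2e^{\lambda\xi_t}\big),\qquad\Phi_t=e^{-\theta Y_t}+\iota\ \text{ at clean times}.\tag{3.12}$$

*Step 2: the drift of $\Phi$.* Up to a function of $\xi$, the exponent of $\Phi$ equals $-\sum_iG(x_i)$, where
$$G(x):=\frac{\theta\lambda}Ne^{\lambda\xi}\int_{-\infty}^x\psi_\xi-h_*(x).$$
By (2.1), $|G-l_*|+|G'-l_*'|\lesssim K/N$ uniformly in $x$. Itô's formula shows that the drift of $\Phi$ is $\Phi$ times
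$$-\theta\,\mathrm{drift}(Y)+\sum_i(h_*''-ch_*'+f_ih_*)(x_i)+\sum_iG'(x_i)^2+\sum_{i,j}\frac{b_id_j}{\beta N}\,\mathcal E\big(G(x_i)-G(x_j)\big).$$
Note that
$$\mathcal E(z-z')=\mathcal E(z)+\mathcal E(-z')+(e^{-z}-1)(e^{z'}-1),\qquad\sum_i(l_*+l_*')(x_i)\lesssim K.$$
Dropping the product terms and replacing $G$ by $l_*$ therefore costs $O(K^2/N)$. The equation for $h$ then reduces the expression to
$$\sum_i\Big((f_i-r)h_*+(b_i-b_0)\mathcal E(l_*)+(d_i-d_0)\mathcal E(-l_*)\Big)(x_i)+O\big(K^C(\|v\|_0^2+N^{-1})\big).$$

We have $|b_i-b_0|+|d_i-d_0|\lesssim i/N$ and $\mathcal E(\pm l_*)\lesssim\min(y,y^2)$. By (2.2) with $F(u)=u^2$, the corresponding terms are at most
$$CN\langle\min(y,y^2),U^2\rangle\lesssim N^{-1}\langle e^{2\lambda x},\phi_\xi^2\rangle+\langle e^{\lambda x},v^2\rangle\lesssim K^C/N+\|v\|_0^2.$$

By (2.2), the remaining sum equals $N\langle h_*',f(U)-rU\rangle$. Replacing $U$ by $\phi_\xi$ costs at most
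$$CN\langle h_*',\phi_\xi|v|+v^2\rangle\lesssim K^Cr_N\|v\|_0+\|v\|_0^2.$$
After an integration by parts, what is left is
$$\Sigma(\xi):=N\big\langle h_*,(f'(\phi_\xi)-r)p_\xi\big\rangle.$$
The quantities $T/N$, $Tr_N^2$ and $\mathcal V$ are all negligible. Hence, for every stopping time $\tau'\le\tau$,
$$\mathbb E\Phi_{\tau'}=e^{-\theta}+\mathbb E\int_0^{\tau'}\Phi_t\,\Sigma(\xi_t)\,dt+\iota,\qquad\mathbb EY_{\tau'}=1+\iota.\tag{3.13}$$

Since $\mathcal Lp=0$,
$$\int e^{\alpha\lambda x}(f'(\phi)-r)p\,dx=-\Big[e^{\alpha\lambda x}(p'+\lambda p)\Big]_{-\infty}^{+\infty}=sp_\infty.$$
Put $C_*:=b_0Ap_\infty\psi_\infty^\alpha$. By (3.11), $|\Sigma(\xi)|\lesssim r_N(1+|\xi|)e^{\alpha\lambda\xi}$, and
$$\Sigma(\xi)/r_N\longrightarrow C_*\theta^\alpha e^{\alpha\lambda\xi}\quad\text{locally uniformly in }\xi.\tag{3.14}$$
Together with (3.12), the first bound gives $|\Phi_t\Sigma(\xi_t)|\le Cr_N$, with no factor $K$.

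*Step 3: conclusion.* By (3.12) and (3.13), $\mathbb E\,\mathcal E(\theta(Y_{\tau'}-1))\le C\varepsilon$ for every stopping time $\tau'\le\tau$. Taking $\theta=1$, we see that all of Lemma 3.4 applies, and that $\sup_{t\le\tau}|Y_t-1|\to0$ in probability.

Consequently $\xi_t\to0$ and $\Phi_t\to e^{-\theta}$ in probability, uniformly over clean times. These times fill all but a vanishing fraction of $[0,\tau]$, and $\tau/T\to1$. By bounded convergence in (3.13),
$$\mathbb E\Phi_\tau=e^{-\theta}\big(1+C_*\theta^\alpha\varepsilon\big)+o(\varepsilon).$$
The time $\tau$ is clean except with probability $o(\varepsilon)$. So (3.12) yields, for each $\theta>0$,
$$\varepsilon^{-1}\,\mathbb E\,\mathcal E(\theta J)\longrightarrow C_*\theta^\alpha.$$

Finally,
$$J-\log(1+J)=\int_0^\infty e^{-\theta}\,\mathcal E(\theta J)\,\frac{d\theta}\theta.$$
Since $J\ge-\frac12$, we have $\mathcal E(\theta J)\le C\theta(1+\theta)e^{\theta/2}\mathcal E(J)$, with $C$ independent of $\theta$. Dominated convergence and $\mathbb EJ=\iota$ give
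$$\mathbb E\log Y_\tau=-\big(C_*\Gamma(\alpha)+o(1)\big)\varepsilon=(\lambda\kappa+o(1))\varepsilon.$$
This proves Proposition 3.1 for $\alpha\le2$. ∎

### 3.4 Proof of Proposition 3.1 for $\alpha>2$

By Lemma 3.2, the expected bracket in (3.2) is $O(\varepsilon)$. By Proposition 3.3, $\mathcal V=O(\varepsilon)$. Since $|Y_t-1|+|\xi_t|=o_\eta(1)$ for $t<\tau$, Itô's formula gives
$$\mathbb EJ^2=\frac{\lambda^2}N\,\mathbb E\int_0^\tau\!\!\int\langle\psi,\tilde{\mathsf e}\rangle^2\,\nu_{U_t}(d\mathsf e)\,dt+o_\eta(1)\varepsilon+\iota=O(\varepsilon).\tag{3.15}$$
In particular, all of Lemma 3.4 applies.

Taylor's formula in (3.2) gives
$$\mathbb EJ=\lambda\,\mathbb E\int_0^\tau\mathcal B(\tilde v_t)\,dt+o_\eta(1)\varepsilon+\iota.$$
The quadratic form $\mathcal B$ is bounded for $\|\cdot\|_0$. By Proposition 3.3(ii), we may replace $\tilde v$ by $n$ and extend the integral to $[0,\infty)$, with errors of the same form. Itô's isometry then yields
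$$\mathbb EJ=\frac\lambda N\,\mathbb E\int_0^\tau\!\!\int\mathcal Q\big(((1-\chi_R)\mathsf e)(\cdot+\xi_t)\big)\,\nu_{U_t}(d\mathsf e)\,dt+o_\eta(1)\varepsilon+\iota.\tag{3.16}$$

We pass to the limit in (3.15) and (3.16). The integrands are continuous in the positions $x,y$ that define $\mathsf e$, and the cutoff $\chi_R$ disappears on bounded sets. They are bounded by $C(W^2+\bar w^2)(x)+C(W^2+\bar w^2)(y)$.

These weights are uniformly integrable under $T^{-1}\mathbb E\int_0^\tau\mu_t\,dt$. Indeed, by Lemma 3.2, the region $|x|\ge\ell$ contributes at most $Ce^{-\gamma\ell}+\iota$ to the integral of $W^2$. This also controls $\bar w^2$ on $x\le-\ell$. As in (3.10), the region $x\ge\ell$ contributes at most $Ce^{-(\alpha\lambda-2a)\ell}+\iota$ to the integral of $\bar w^2$.

At clean times, $\tilde U_t\to\phi$ uniformly. These times fill all but a vanishing fraction of $[0,\tau]$, and $\tau/T\to1$ in probability. As $T/N=\varepsilon$, we obtain
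$$\frac{\mathbb EJ}\varepsilon=\lambda\int\mathcal Q\,d\nu_\phi+o(1)+o_\eta(1),\qquad\frac{\mathbb EJ^2}\varepsilon=\lambda^2\int\langle\psi,\mathsf e\rangle^2\nu_\phi(d\mathsf e)+o(1)+o_\eta(1).$$
We have $|J|=o_\eta(1)$ unless (F5) holds, which has negligible probability. Also $-\frac12\le J\le CK$ always. Hence
$$\mathbb E\log Y_\tau=\mathbb EJ-\tfrac12(1+o_\eta(1))\,\mathbb EJ^2+\iota.$$
In view of (2.5), this proves Proposition 3.1 for $\alpha>2$. ∎

### 3.5 Proof of Theorem 2.5

*Step 1: monotonicity.* Two systems with $U_0\le U_0'$ can be coupled so that $U_t\le U_t'$ for all $t$. Use the same events $(i,j)$ in both. After each event, pair the particles of equal rank, and give paired particles the same Brownian increments until the next event. Both operations preserve the componentwise order of the ranked positions.

*Step 2: repairing a failed block.* Let $\phi^N$ be $\phi$ rounded to the nearest multiple of $1/N$. It is an $N$-particle configuration, and $\langle W,|\phi^N-\phi|\rangle\lesssim N^{-\gamma'}$ for some $\gamma'>0$. For $z>0$, set
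$$U^+:=\max(U_\tau,\phi^N_z),\qquad U^-:=\min(U_\tau,\phi^N_{-z}).$$
These are $N$-particle configurations, and $U^-\le U_\tau\le U^+$. Up to the rounding error,
$$|U^+-\phi_z|\le\min(U_\tau,1-\phi_z),\qquad|U^--\phi_{-z}|\le\min(1-U_\tau,\phi_{-z}).$$
By (3.3), $\langle e^{\lambda x},U_\tau\rangle+\langle e^{-\rho x},1-U_\tau\rangle\lesssim K$. Also $U_\tau\le2Ke^{-\lambda x}$ and $1-U_\tau\le2Ke^{\rho x}$. Since $\rho<\lambda_*$ and $\lambda<\alpha\lambda$, it follows, after decreasing $\gamma'$, that
$$\langle W_{\pm z},|U^\pm-\phi_{\pm z}|\rangle\lesssim Ke^{-\gamma'z}+N^{-\gamma'}.$$
Choose $z=C_1\Lambda$ with $C_1$ large. Then $U^\pm$ is clean around $\pm z$.

Let $\Delta^\pm:=\pm z$ if the block fails, and $\Delta^\pm:=\xi_\tau$ otherwise. On failure, both $|\Delta^\pm|$ and $|\log Y_\tau|$ are $O(\Lambda)$. By Proposition 3.1,
$$\mathbb E\Delta^\pm=\lambda^{-1}\mathbb E\log Y_\tau+O(1/L)+O(\Lambda\varepsilon/K)=\big(\kappa+o(1)+o_\eta(1)\big)\,r_N\,\mathbb E\tau.$$
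Letting $\eta=\eta_N$ tend to $0$ slowly enough, we find $\vartheta_N\to0$ such that
$$|\mathbb E\Delta^\pm-\kappa r_N\mathbb E\tau|\le\vartheta_Nr_N\,\mathbb E\tau\tag{3.17}$$
for every initial configuration that is clean around $0$.

*Step 3: joining the blocks.* Any initial configuration lies below a translate of $\phi^N$. Start an auxiliary system from this translate, and run it in successive blocks. Recenter by $\Delta^+$ after each block, and replace $U_\tau$ by $U^+$ after each failure. By Step 1, with the particles paired afresh after each replacement, the auxiliary system dominates the original one at all times.

Let $\tau_j$ and $\Delta^+_j$ be the duration and the displacement of the $j$th block. For fixed $N$ they are bounded. Conditionally on the past, they satisfy (3.17), and $\tau_j$ has mean at least $T/2$. Put $t_m:=\sum_{j\le m}\tau_j$. The strong law for martingales gives, almost surely as $m\to\infty$,
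$$t_m\ge mT/2-o(m),\qquad\sum_{j\le m}\Delta_j^+\le(\kappa+\vartheta_N)r_N\,t_m+o(m).$$
By (3.3), during block $m+1$ all auxiliary particles stay within $CL$ of $\sum_{j\le m}\Delta^+_j$. Returning to the original frame, we obtain the upper bound of Theorem 2.5. The lower bound follows in the same way, using $U^-$ and $\Delta^-$. ∎

## Appendix A. Proof of Lemma 2.2

Conjugation by $w$ turns $\mathcal L$ into an operator on $L^2$ of the form $\partial_x^2$ plus lower-order terms with bounded coefficients. Thus $\mathcal L$ and its rank-one perturbation generate analytic semigroups. For $t\le1$, the three bounds follow from those of the heat semigroup by Duhamel's formula. It remains to prove exponential decay on $H$.

The limiting operators at $+\infty$ and $-\infty$ have spectral bounds $a^2-ca+r<0$ and $\rho^2+c\rho+f'(1)<0$. To the right of these values, the spectrum of $\mathcal L$ consists of isolated eigenvalues of finite multiplicity [13, Appendix to Chapter 5, Theorem A.2].

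Let $\mathcal Lg=zg$, with $0\ne g\in H$ and $\operatorname{Re}z\ge0$. The two possible decay rates at $+\infty$ are $c/2\pm\sqrt{s^2/4+z}$. The smaller has real part at most $\lambda<a$, so $g$ decays at the larger one. Hence $g\in L^2(e^{cx}dx)$. On that space $\mathcal L$ is self-adjoint, with quadratic form
$$-\int e^{cx}p^2\,|(g/p)'|^2\,dx.$$
So $z=0$ and $g$ is a multiple of $p$. This eigenvalue is algebraically simple, since $\psi\in H^*$ and $\langle\psi,p\rangle\ne0$. Consequently
$$e^{t\mathcal L}g=\langle\psi,g\rangle p+O(e^{-\omega t}\|g\|).$$

Finally, $S_tg=e^{t\mathcal L}g-j(t)p$, where $j(0)=0$ and $j'=\langle k,e^{t\mathcal L}g\rangle-j$. The function $j$ converges exponentially to $\langle\psi,g\rangle$. The claim follows after decreasing $\omega$. ∎

## Appendix B. Proof of Lemma 3.2

Since $U_0$ is clean, $\langle W,\mu_0\rangle\le C$. Hence $W|v_0|\le C$ pointwise, and $\langle W^2,v_0^2\rangle\le C/L$.

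The function $U_0$ takes values in $N^{-1}\mathbb Z$. Distinguishing whether $U_0\le2\phi$ or not, we get $U_0/N\le2\phi/N+4v_0^2$. The same holds for $1-U_0$ and $1-\phi$. Integrating against the weights gives
$$\langle m,\mu_0\rangle/N\le C/L$$
for both choices of $m$.

For $t<\tau$, the particle of rank $i$ satisfies $|i/N-\phi_\xi(x_i)|\le\eta$, and $\xi\ge-1$. So there is a constant $x_*$ such that $f_i\le f'(1)/2$ whenever $x_i\le-x_*$. For $m=e^{-2\rho x}\sigma(-x-\ell)$,
$$m''-cm'\le\big((2\rho+\gamma)^2+c(2\rho+\gamma)\big)m,$$
and $m\le Ce^{-\gamma\ell}$ on $[-x_*,\infty)$. By Proposition 2.4, there is $\omega'>0$ such that
$$d\langle m,\mu_t\rangle\le\big(-\omega'\langle m,\mu_t\rangle+Ce^{-\gamma\ell}\big)dt+dM_t(m').\tag{B.1}$$
Taking expectations at $\tau\le2T$ proves the bound for this $m$.

Now let $\alpha>2$ and $m=e^{2\lambda x}\sigma(x-\ell)$. Then
$$m''-cm'+rm\le\big(\lambda^2(2-\alpha)+4\lambda\gamma+\gamma^2\big)m\le-\tfrac12\lambda^2(\alpha-2)m.$$
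Here $\xi\le1$. For $x_*$ large and $\eta_0$ small, we therefore have $f_i\le r+\lambda^2(\alpha-2)/4$ whenever $x_i\ge x_*$. So (B.1) holds again.

Finally, let $Z_t:=\langle e^{-\rho x},\mu_t\rangle$. In the same way, its drift is at most $C-\omega'Z_t$, which is negative when $Z_t$ exceeds a constant. Since $Z_0\le C$, the process can reach $K/2$ only if its martingale part reaches $K/8$ in absolute value. The expected bracket of that martingale is at most
$$\frac CN\,\mathbb E\int_0^\tau\langle e^{-2\rho x},\mu_t\rangle\,dt\le C\Big(\frac1L+\frac TN\Big)\le C\varepsilon.$$
Doob's inequality concludes the proof. ∎

## Appendix C. Proof of Lemma 3.5

The bounds on $l$ and $l'$ follow from those on $q$ and from $q\le r/b_0<1$. Substituting $q=1-e^{-l}$ in the equation for $q$, and using $r=b_0-d_0$, gives $l''-cl'+rl=\mathcal S$. This is the equation for $h$.

Let $\mathcal G(x):=s^{-1}\min(e^{\lambda x},e^{\alpha\lambda x})$, so that $\mathcal G''-c\mathcal G'+r\mathcal G=-\delta_0$. Both $\mathcal S$ and $q^2$ are nonnegative and $O(\min(1,e^{2\lambda x}))$. We claim that
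$$h=\mathcal G*\mathcal S,\qquad e^{\lambda x}-q=b_0\,\mathcal G*q^2.$$
In each case, the difference of the two sides is a linear combination of $e^{\lambda x}$ and $e^{\alpha\lambda x}$. It is $o(e^{\lambda x})$ at $-\infty$ and $O(e^{\lambda x})$ at $+\infty$, so it vanishes.

The first identity gives $h\ge0$ and $0\le h'\le\alpha\lambda h$. The bounds $h\le e^{\lambda x}$ and $h'\le\lambda e^{\lambda x}$ follow from $l,l'\ge0$.

Since $l=q+O(q^2)$, the second identity gives, as $x\to-\infty$,
$$h(x)=\frac{b_0}s\,e^{\alpha\lambda x}\int_x^\infty e^{-\alpha\lambda z}q(z)^2\,dz+O(e^{2\lambda x}).$$
The integral converges to $A$ if $\alpha<2$, and is equivalent to $|x|$ if $\alpha=2$. ∎
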